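\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
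\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Bad}{\mathbf{Bad}}
\renewcommand{\emptyset}{\varnothing}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title[Continuous families of bounded orbits]{Continuous families of bounded orbits and\\ a topological form of Davenport's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a semisimple Lie group, $\Gamma$ a lattice in $G$, and $F^+$ a one-parameter $\Ad$-diagonalizable subsemigroup. Let $\kappa$ be the least codimension of an unstable Schubert variety attached to a cusp of $G/\Gamma$. We prove the following two results, and show that $\kappa$ is optimal in both.
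\begin{enumerate}
\item[(i)] Every continuous family of points of $G/\Gamma$ with fewer than $\kappa$ parameters can be perturbed to a continuous family of uniformly bounded $F^+$-orbits.
\item[(ii)] Every compact subset of $G/\Gamma$ of topological codimension less than $\kappa$ contains a point with bounded $F^+$-orbit. No regularity or nondegeneracy is required.
\end{enumerate}
For example, the set of badly approximable $m\times n$ matrices is $(\min(m,n)-2)$-connected. It meets the graph of every continuous map $\RR^{mn-k}\to\RR^k$ with $k<\min(m,n)$ in a set of Hausdorff dimension at least $mn-k$. We find the sharp threshold for all weights and for geodesics on locally symmetric spaces, and we show that the topological analogue of Schmidt's conjecture is false.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

\subsection{Bounded orbits on homogeneous spaces}
Throughout, $G$ is a connected semisimple Lie group with finite center and without compact factors, $\Gamma$ is a lattice in $G$, and $X=G/\Gamma$. Let $F=\{g_t:t\in\RR\}$ be an unbounded one-parameter subgroup such that every $\Ad(g_t)$ is diagonalizable over $\CC$. Write $F^{\pm}=\{g_{\pm t}:t\geq0\}$ and
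$$
H=\{h\in G:g_{-t}hg_t\to e\text{ as }t\to+\infty\},\qquad E_{H,x}=\{h\in H:F^+hx\text{ is bounded}\}.
$$

The size of the set of bounded orbits is now well understood. After the work of Schmidt \cite{Sch69} and Dani \cite{Da85,Da86}, Kleinbock and Margulis \cite{KM96} proved that it has full Hausdorff dimension. An, Guan and Kleinbock \cite{AGK} conjectured that it is hyperplane absolute winning (HAW), and Wu \cite{Wu26a,Wu26b} has recently proved this in general.

Two basic questions are not answered by these theorems.
\begin{enumerate}
\item[(Q1)] Which subsets of $H$ are forced to contain a point of $E_{H,x}$?
\item[(Q2)] Can one bounded orbit be deformed into another through bounded orbits?
\end{enumerate}
Indeed, the complement of the rational hyperplanes in $\RR^N$ is HAW, but it misses hypersurfaces and is totally disconnected. Question (Q1) is the general form of Davenport's problem on badly approximable points of manifolds. For vectors it has been answered on sufficiently smooth manifolds, under nondegeneracy or Diophantine conditions, by Badziahin--Velani \cite{BV14}, Beresnevich \cite{Be15}, Beresnevich--Nesharim--Yang \cite{BNY22} and Datta--Shao \cite{DS26}. On (Q2), the closest results that we know concern rank one, where Schroeder \cite{Sc00} and Buyalo--Schroeder \cite{BS02} constructed bounded geodesics and Sierpi\'nski-type sets of nondense geodesics. Chaika and Hensel \cite{CH19} treat an analogous question for measured foliations.

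We show that, in the topological category, both questions are governed by one integer. Call a proper parabolic subgroup $P$ of $G$ a \textsl{cusp parabolic} if its unipotent radical $R_u(P)$ meets $\Gamma$ in a lattice of $R_u(P)$, and $P$ is maximal with this property. For irreducible arithmetic lattices these are the maximal $\QQ$-parabolic subgroups. Let $v_P\in\bigwedge\fg$ span the top exterior power of $\Lie(R_u(P))$.

\begin{definition}\label{D:kappa}
Put
$$
\kappa=\kappa(F^+):=\min_P\ \codim_G\{g\in G:g_tgv_P\to0\text{ as }t\to+\infty\},
$$
where $P$ runs over the cusp parabolics. The empty set has infinite codimension, and $\kappa=\infty$ if $X$ is compact.
\end{definition}

The set in this definition is the preimage of a union of Schubert cells in $G/P$, so $\kappa$ can be read off from the root system. It is always at least $1$. Below, $\dim$ is the covering dimension and $\dim_H$ is the Hausdorff dimension.

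\begin{theorem}\label{T:main}
Let $\Omega$ be a compact metric space with $\dim\Omega<\kappa$, and let $x:\Omega\to X$ be continuous. Let $\Omega_0\subseteq\Omega$ be a closed, possibly empty, set such that $F^+x(\Omega_0)$ is bounded. Then there are continuous maps $h:\Omega\to H$, arbitrarily close to the constant map $e$ and equal to $e$ on $\Omega_0$, such that
$$
\{g_th(\omega)x(\omega):t\geq0,\ \omega\in\Omega\}\quad\text{is bounded in }X.
$$
If $\kappa<\infty$, this fails for some map of the $\kappa$-dimensional disk.
\end{theorem}

\begin{corollary}\label{C:X}
Every nonempty compact set $\cK\subseteq X$ with $\dim X-\dim\cK<\kappa$ contains a point with bounded $F^+$-orbit. If $\dim X-\dim\cK$ is also less than $\kappa(F^-)$, then $\cK$ contains a point with bounded $F$-orbit.
\end{corollary}

On the horospherical subgroup we can say more. Let $\lambda$ and $\sigma$ be the maximum and the sum of the Lyapunov exponents of $\Ad(g_t)$ on $\Lie(H)$. Thus $\sigma/\lambda=\dim H$ when all the exponents are equal.

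\begin{theorem}\label{T:H}
Suppose that $\kappa<\infty$. Then the following hold for every $x\in X$.
\begin{enumerate}
\item[(i)] If $\cK\subseteq H$ is compact and nonempty and $k:=\dim H-\dim\cK<\kappa$, then
$$
\cK\cap E_{H,x}\neq\emptyset\qquad\text{and}\qquad\dim_H(\cK\cap E_{H,x})\geq\sigma/\lambda-k.
$$
On the other hand, $E_{H,x}$ misses a smooth submanifold of codimension $\kappa$.
\item[(ii)] The space $E_{H,x}$ is $(\kappa-2)$-connected but not $(\kappa-1)$-connected. In particular, it is path-connected if and only if $\kappa\geq2$.
\end{enumerate}
\end{theorem}

These results do not imply the winning property, and they do not follow from it. When $\kappa=1$ they add nothing to what is known about (Q1).

\subsection{Badly approximable matrices}
A \textsl{weight} is a pair $(\br,\bs)\in\RR_{>0}^m\times\RR_{>0}^n$ with $\sum r_i=\sum s_j=1$. A real $m\times n$ matrix $A$ belongs to $\Bad(\br,\bs)$ if
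$$
\inf_{\mathbf q\in\ZZ^n\setminus\{0\},\ \mathbf p\in\ZZ^m}\ \max_i|(A\mathbf q-\mathbf p)_i|^{1/r_i}\cdot\max_j|q_j|^{1/s_j}>0.
$$
For $I\subseteq\{1,\dots,m\}$ and $J\subseteq\{1,\dots,n\}$ write $r(I)=\sum_{i\in I}r_i$ and $s(J)=\sum_{j\in J}s_j$, and set
\begin{equation}\label{E:kappa-rs}
\kappa(\br,\bs):=\min\{|I|\cdot|J|:r(I)+s(J)>1\}.
\end{equation}
Nonempty $I,J$ satisfy $|I|+|J|\leq|I||J|+1$. It follows that $\kappa(\br,\bs)=\min(m,n)$ for equal weights, and $\kappa(\br,\bs)\geq\min(m,n)-1$ for all nearby weights.

\begin{theorem}\label{T:matrix}
Let $(\br,\bs)$ be any weight.
\begin{enumerate}
\item[(i)] If $\cK\subseteq\RR^{m\times n}$ is compact and nonempty and $k:=mn-\dim\cK<\kappa(\br,\bs)$, then $\cK$ meets $\Bad(\br,\bs)$, and
$$
\dim_H(\cK\cap\Bad(\br,\bs))\geq\frac{m+n}{\max_ir_i+\max_js_j}-k.
$$
On the other hand, $\Bad(\br,\bs)$ misses a linear subspace of codimension $\kappa(\br,\bs)$.
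\item[(ii)] The space $\Bad(\br,\bs)$ is $(\kappa(\br,\bs)-2)$-connected but not $(\kappa(\br,\bs)-1)$-connected. In particular, it is path-connected if and only if $\max_ir_i+\max_js_j\leq1$.
\end{enumerate}
\end{theorem}

For equal weights the bound in (i) equals $\dim\cK$. So Davenport's problem has a positive answer on \textsl{every} topological submanifold of codimension less than $\min(m,n)$. For instance, any two badly approximable $2\times2$ matrices are joined by a path of badly approximable matrices. Also, the graph of any continuous function $\RR^3\to\RR$ contains a set of such matrices of Hausdorff dimension at least $3$.

Schmidt's conjecture, in the form proved in \cite{Wu26a}, says that countable intersections of the sets $\Bad(\br,\bs)$ are still HAW. The topological properties above behave in the opposite way.

\begin{theorem}\label{T:several}
Arbitrarily close to the equal weight there are $mn$ weights for which the intersection of the sets $\Bad(\br,\bs)$ has covering dimension zero. In particular, this intersection is totally disconnected and misses a compact set of codimension one.
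\end{theorem}

If $\min(m,n)\geq3$, then each of these $mn$ sets is path-connected and meets every compact set of codimension one.

\subsection{Bounded geodesics on locally symmetric spaces}
Let $K$ be a maximal compact subgroup of $G$, with Cartan decomposition $\fg=\fk\oplus\fp$. Suppose that $\Gamma$ is torsion-free and not cocompact, and put $M=K\backslash G/\Gamma$. For a unit vector $Y\in\fp$ write $\kappa(Y)=\kappa(\{\exp(tY)\}_{t\geq0})$, and set $\kappa(M)=\min_Y\kappa(Y)$. In rank one $\kappa(M)=\dim M-1$. If $G$ is a complex group, then all Schubert cells have even codimension and so $\kappa(M)\geq2$.

\begin{theorem}\label{T:geo}
Let $p\in M$. Every nonempty compact subset of the unit sphere $S_pM$ of codimension less than $\kappa(M)$ contains the direction of a bounded geodesic ray. On the other hand, $S_pM$ has a smooth submanifold of codimension $\kappa(M)$ that consists of directions of divergent rays.
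\end{theorem}

\subsection{Organization of the paper and strategy of the proof}
In Section \ref{S:pre} we collect facts from dimension theory. In Section \ref{S:cusp} we encode the cusps by finitely many discrete sets of vectors. For suitable thresholds, each set contributes at most one short line at any time. This use of thresholds goes back to Schmidt \cite{Sch69} and Eskin--Margulis \cite{EM04}.

We then follow the family along the flow and perturb it at regular intervals, as Hancock \cite{Ha78} and Przytycki \cite{Pr80} did for paths under Anosov diffeomorphisms. When a vector first becomes short, we push it off its contracting locus. As in Schmidt's work, one push protects it forever. The difficulty is that the family is stretched exponentially and has no regularity, while the margin of the push must not deteriorate. Section \ref{S:general} supplies a general position statement whose margin is independent of the family.

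Section \ref{S:approx} carries out the construction, and a randomized version of it that gives the bounds on Hausdorff dimension. In Section \ref{S:proofs} we deduce the main theorems.

\section{Preliminaries}\label{S:pre}

\subsection{Covering dimension}
A \textsl{$k$-colored cover} is a finite open cover $\cO_0\cup\dots\cup\cO_k$ in which each family $\cO_j$ consists of pairwise disjoint sets. We use the following facts about separable metric spaces; see \cite{En78}.
\begin{enumerate}
\item[(D1)] (Ostrand) A compact space of dimension at most $k$ has $k$-colored covers of arbitrarily small mesh.
\item[(D2)] A countable union of closed sets of dimension at most $k$ has dimension at most $k$.
\item[(D3)] (Hurewicz) If $\cK$ is compact and $\varphi:\cK\to\cS$ is continuous, then $\dim\cK\leq\dim\cS+\max_y\dim\varphi^{-1}(y)$.
\item[(D4)] If $E\subseteq\RR^N$ has dimension zero, then some nonempty bounded open set has boundary disjoint from $E$. Such a boundary has dimension $N-1$.
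\end{enumerate}

\begin{lemma}\label{L:cubes}
Every compact polyhedron of dimension $k$ is homeomorphic to a set $\Omega\subset\RR^{k'}$, for some $k'$, with the following property. There is a constant $C$ such that, for every $0<\ell\leq1$, the set $\Omega$ has a $k$-colored cover of mesh at most $\ell$ with at most $C\ell^{-k}$ members. This cover has a partition of unity $(\varphi_O)$ such that $\sum_O\varphi_Oz_O$ is $C/\ell$-Lipschitz whenever the vectors $z_O$ have norm at most $1$.
\end{lemma}
\begin{proof}
Radial projection identifies a simplicial complex on $k'$ vertices with the set of $y\in[0,1]^{k'}$ such that $\max y_i=1$ and the support of $y$ is a simplex. This set is a union of faces of the cube. Cut it into cubes of side comparable to $\ell$, and take the open stars of the vertices of the barycentric subdivision. Color each vertex by the dimension of the cube of which it is the center, and let $\varphi_O$ be the barycentric coordinates.
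\end{proof}

\subsection{Stable intersections}

\begin{lemma}\label{L:Alex}
Let $\cK\subseteq\RR^N$ be compact and nonempty, and put $k=N-\dim\cK$. There are a compact polyhedron $\Omega$ of dimension $k$ and a continuous map $f:\Omega\to\RR^N$ such that the image of every continuous map sufficiently close to $f$ meets $\cK$.
\end{lemma}
\begin{proof}
By Alexandroff's theorem \cite{Al32,Dr01}, $\dim\cK$ equals the integral cohomological dimension of $\cK$. So there is an open set $O$ with $\check H^{N-k}_c(O\cap\cK;\ZZ)\neq0$. By duality, $H_k(O,O\setminus\cK;\ZZ)\neq0$. A nonzero class is carried by a map $f$ from a $k$-dimensional polyhedral pair to $(O,O\setminus\cK)$. A nearby map is homotopic to $f$ as a map of pairs. If its image missed $\cK$, the class would vanish.
\end{proof}

\begin{lemma}\label{L:link}
Let $Z\subseteq\RR^N$ be a real algebraic set of codimension $k\geq1$. There is an embedded $k$-disk whose boundary misses $Z$ and is not null-homotopic in $\RR^N\setminus Z$. The image of every continuous map sufficiently close to this embedding meets $Z$.
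\end{lemma}
\begin{proof}
Take a small disk transversal to $Z$ at a nonsingular point of top dimension. The set $Z$ carries a fundamental class modulo $2$ \cite{BH61}, and the boundary of the disk has linking number $1$ with this class. Both assertions follow.
\end{proof}

\section{The Cusp Vectors}\label{S:cusp}

The flow $g_t$ is the product of an $\Ad$-$\RR$-diagonalizable flow and a commuting flow with compact closure. Dropping the second factor changes neither $H$, $\kappa$, $\sigma$, $\lambda$ nor the bounded orbits. So we assume that $g_t=\exp(tY)$ with $Y$ diagonalizable over $\RR$. We rescale time so that the positive eigenvalues of $\mathrm{ad}\,Y$ are at least $1$. Every representation is given a Euclidean norm for which the eigenspaces of $Y$ are orthogonal. We also assume that $X$ is not compact, since otherwise there is nothing to prove.

\subsection{Uniqueness of short lines}

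\begin{proposition}\label{P:cusp}
There are finitely many cusp parabolics $P_i$ $(i\in\cI)$, representing all $G$-conjugacy classes of cusp parabolics, with the following property. Let $V_i$ be the $G$-module generated by $v_{P_i}$, and let $\cF_i=G[v_{P_i}]\subseteq\mathbb P(V_i)$. Then there are nonempty $\Gamma$-invariant closed discrete sets $\Delta_i\subset V_i\setminus\{0\}$, whose elements span lines in $\cF_i$, for which the following holds. For $x=g\Gamma$ put
$$
\Delta_i(x)=g\Delta_i,\qquad\mu_i(x)=\min\{\|v\|:v\in\Delta_i(x)\}.
$$
\begin{enumerate}
\item[(i)] A subset of $X$ is bounded if and only if all the functions $\mu_i$ are bounded away from zero on it.
\item[(ii)] For every $R>1$ there are arbitrarily small $c_i>0$ $(i\in\cI)$ such that, whenever $\mu_j(x)\geq c_j$ for all $j$, the vectors of norm at most $Rc_i$ in $\Delta_i(x)$ lie on one line, for each $i$.
\end{enumerate}
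\end{proposition}

\begin{proof}
We divide the proof into three steps.
\medskip

\textsl{Step 1: Reductions.} The group $\Ad(\Gamma)$ has finite index in a product of irreducible lattices of direct factors of $\Ad(G)$, and $X$ is a finite cover of the corresponding product of quotients. We may treat the factors separately and ignore the compact ones. If $G$ has real rank one, take for $\Delta$ the union of the $\Gamma$-orbits of the vectors $v_P$ of finitely many cusp representatives. The sets $\{g:\|gv\|<c\}$ with $v\in\Delta$ correspond to horoballs. For small $c$ these are disjoint unless the vectors are proportional, and their complement is compact modulo $\Gamma$ \cite{GR70}. This gives (i) and (ii).

In the remaining case, Margulis' arithmeticity theorem (see \cite{Mo15}) gives $G=\bG(\RR)^\circ$, where $\bG$ is an adjoint $\QQ$-simple group and $\Gamma\subset\bG(\QQ)$ is arithmetic.
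\medskip

\textsl{Step 2: Short vectors in a Siegel set.} Fix a maximal $\QQ$-split torus $\mathbf S$ and simple $\QQ$-roots $\alpha_i$, $i\in\cI$. Let $P_i$ be the standard maximal $\QQ$-parabolics. Take $v_i=v_{P_i}$ rational, and let $\chi_i$ be its weight. Then $\chi_i$ is a positive multiple of the $i$-th fundamental weight. Hence
\begin{equation}\label{E:Cartan}
\alpha_i=\sum_ja_{ij}\chi_j\qquad\text{with }a_{ii}>0\text{ and }a_{ij}\leq0\text{ for }j\neq i,
\end{equation}
and $\chi_i$ is a nonnegative combination of simple roots in which $\alpha_i$ occurs. The $\chi_i$-weight space of $V_i$ is $\RR v_i$. All other weights have the form $\chi_i-\sum_jn_j\alpha_j$ with integers $n_j\geq0$ and $n_i\geq1$.

By reduction theory \cite[\S\S12,15]{Bo69}, there is a finite set $\Xi\subset\bG(\QQ)$ such that every $g\in G$ can be written as
$$
g=b\exp(a)\xi\gamma,\qquad\xi\in\Xi,\quad\gamma\in\Gamma,\quad a\in\Lie(\mathbf S(\RR)),
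$$
where $b$ lies in a fixed compact set and all $\alpha_j(a)$ are bounded above by a fixed constant. Put $\Delta_i=\Gamma\Xi^{-1}v_i$. The set $\Xi\Delta_i$ lies in a lattice of $V_i(\QQ)$.

For $v\in\Delta_i$ put $w=\xi\gamma v$, so that $\|gv\|\asymp\|\exp(a)w\|$. The value $w=v_i$ occurs. If $w\in\RR v_i$, then $\|gv\|\gg e^{\chi_i(a)}$. Otherwise $w$ has a component of norm $\gg1$ in another weight space, since the weight spaces are rational. In that case $\|gv\|\gg e^{\chi_i(a)-\alpha_i(a)}$. Therefore, with $x=g\Gamma$,
\begin{equation}\label{E:gap}
\mu_i(x)\asymp e^{\chi_i(a)},\qquad\|v\|\gg\mu_i(x)e^{-\alpha_i(a)}\quad\text{for all }v\in\Delta_i(x)\text{ outside one line}.
\end{equation}

\textsl{Step 3: Conclusion.} If all $\chi_i(a)$ are bounded below, then so are all $\alpha_i(a)$, and $a$ is bounded. This proves one implication in (i), and the other is clear.

For (ii), let $a_0$ satisfy $\alpha_j(a_0)=-1$ for all $j$. Put $c_i=e^{T\chi_i(a_0)}$ with $T$ large. Suppose that $\mu_j(x)\geq c_j$ for all $j$ and $\mu_i(x)\leq Rc_i$. By \eqref{E:Cartan} and \eqref{E:gap},
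$$
\alpha_i(a)\leq T\alpha_i(a_0)+a_{ii}\log R+O(1)=-T+a_{ii}\log R+O(1).
$$
So all vectors of $\Delta_i(x)$ outside one line have norm $\gg c_ie^TR^{-a_{ii}}$. This exceeds $Rc_i$ when $T$ is large.
\end{proof}

\subsection{The unstable loci}\label{SS:unstable}
Let $U$ be a nontrivial closed connected subgroup of $H$ normalized by $F$. Put $\fu=\Lie(U)$ and $N=\dim U$. The map $\exp:\fu\to U$ is a diffeomorphism. Let $\pi_i$ be the orthogonal projection of $V_i$ onto the sum of the eigenspaces of $Y$ with nonnegative eigenvalues. Then
\begin{equation}\label{E:protect}
\|g_tv\|\geq\|\pi_iv\|\qquad\text{for all }t\geq0,
\end{equation}
and $g_tv\to0$ if and only if $\pi_iv=0$. For $\zeta=[v]\in\cF_i$ define the real algebraic set
$$
Z_\zeta=\{z\in\fu:\pi_i(\exp(z)v)=0\},\qquad\text{and put}\qquad\kappa_U=\min_{i\in\cI}\ \min_{\zeta\in\cF_i}\ \codim Z_\zeta.
$$
If $v\in\Delta_i(x)$ and $z\in Z_{[v]}$, then the trajectory $F^+\exp(z)x$ diverges. We call the pair $(U,x)$ \textsl{sharp} if $1\leq\kappa_U<\infty$ and $\codim Z_{[v]}=\kappa_U$ for some $i$ and some $v\in\Delta_i(x)$.

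\begin{lemma}\label{L:kappaH}
One has $\kappa_H=\kappa\geq1$. If $\kappa<\infty$, then $(H,x)$ is sharp for every $x\in X$.
\end{lemma}
\begin{proof}
Let $P^-$ be the parabolic subgroup of those $g$ for which $\{g_tgg_{-t}:t\geq0\}$ is bounded. The set $\{[v]\in\cF_i:\pi_iv=0\}$ is $P^-$-invariant, so it is a finite union of $P^-$-orbits. By definition, $\kappa$ is the least codimension of such an orbit as $i$ varies. None of these orbits is open, because an open subset of $\cF_i$ spans $V_i$ and $Y$ has trace zero on $V_i$. So $\kappa\geq1$.

Since $\fg=\Lie(P^-)\oplus\Lie(H)$, each map $H\to\cF_i$, $h\mapsto h\zeta$, is transversal to every $P^-$-orbit. Hence $\kappa_H\geq\kappa$. Now let $P^-\zeta_0\subseteq\cF_i$ be one of the orbits above with codimension $\kappa$. The set $HP^-\zeta_0$ is open, and every $\Gamma$-orbit in $\cF_i$ is dense \cite[Lemma 8.5]{Mo73}. So $H[v]$ meets $P^-\zeta_0$ for some $v\in\Delta_i(x)$. By transversality, $\codim Z_{[v]}=\kappa$.
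\end{proof}

For matrices, put $d=m+n$, $G=\SL_d(\RR)$, $\Gamma=\SL_d(\ZZ)$, and
\begin{equation}\label{E:Dani}
g_t=\diag(e^{r_1t},\dots,e^{r_mt},e^{-s_1t},\dots,e^{-s_nt}),\qquad u_A=\begin{pmatrix}I_m&A\\0&I_n\end{pmatrix}.
\end{equation}
By Dani's correspondence \cite{Da85,Kl98}, $A\in\Bad(\br,\bs)$ if and only if $F^+u_A\ZZ^d$ is bounded.

\begin{lemma}\label{L:kappaU}
For $U=\{u_A:A\in\RR^{m\times n}\}$ one has $\kappa_U=\kappa(\br,\bs)$, and $(U,\ZZ^d)$ is sharp.
\end{lemma}
\begin{proof}
Here the varieties $\cF_i$ are the Grassmannians of $\RR^d=\RR^m\oplus\RR^n$. Let $W$ be a subspace with Pl\"ucker vector $w$ and stabilizer $P$. Then $\|gv_P\|\asymp\|gw\|^d$, so $Z_W=\{A:g_tu_Aw\to0\}$.

Put $W_1=W\cap\RR^m$, and let $W_2$ be the projection of $W$ to $\RR^n$. The subspace $u_AW$ is the graph of a linear map $L_A:W_2\to\RR^m/W_1$, and $A\mapsto L_A$ is a surjective affine map. Let $a$ and $b$ be the dimensions of the cokernel and the kernel of $L_A$. The set of $A$ with given $(a,b)$ has codimension $ab$.

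The projection of $u_AW$ to $\RR^m$ has dimension $m-a$, and $u_AW\cap\RR^n$ has dimension $b$. So $u_Aw$ has a nonzero coordinate that omits a set $I$ of $a$ indices from $\RR^m$ and contains a set $J$ of $b$ indices from $\RR^n$. The weight of this coordinate is $1-r(I)-s(J)$. If $A\in Z_W$, this weight is negative, and so $ab\geq\kappa(\br,\bs)$. Thus $\kappa_U\geq\kappa(\br,\bs)$.

Conversely, let $(I,J)$ attain the minimum in \eqref{E:kappa-rs}. Let $W$ be the rational subspace spanned by the $e_i$ with $i\leq m$, $i\notin I$, and the $e_{m+j}$ with $j\in J$. Then $Z_W$ contains the linear subspace $\{A:a_{ij}=0\text{ for all }i\in I,\ j\in J\}$, which has codimension $|I||J|$.
\end{proof}

\section{Uniform General Position}\label{S:general}

Let $B$ be the closed unit ball of $\fu$, and fix a metric on each $\cF_i$. For $\zeta=[v]\in\cF_i$, $z\in B$ and compact $\Sigma\subseteq B$, put
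$$
\Phi_i(\zeta,z)=\frac{\|\pi_i(\exp(z)v)\|}{\|v\|},\qquad\Phi_i(\zeta,\Sigma)=\min_{z\in\Sigma}\Phi_i(\zeta,z),\qquad\Phi_i(\zeta,\emptyset)=+\infty.
$$
The point of the next proposition is that its constants depend on neither the space $\Omega$, the cover, nor the maps $\zeta_i$.

\begin{proposition}\label{P:general}
Let $0\leq k<\kappa_U$. There are $\delta,\eta\in(0,1)$ with the following property. Let $\Omega$ be a space with a $k$-colored cover and a subordinate partition of unity $(\varphi_O)$. Let $A_i\subseteq\Omega$ and $\zeta_i:A_i\to\cF_i$ $(i\in\cI)$ satisfy
\begin{equation}\label{E:mesh}
\diam\zeta_i(A_i\cap O)\leq\eta\qquad\text{for all }i\text{ and all members }O\text{ of the cover}.
\end{equation}
Then there are points $z_O\in B$, with $z_O=0$ whenever $O$ meets no $A_i$, such that the map $z=\sum_O\varphi_Oz_O$ satisfies
$$
\Phi_i(\zeta_i(\omega),z(\omega))\geq\delta\qquad\text{for all }i\in\cI\text{ and }\omega\in A_i.
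$$
\end{proposition}

\begin{proof}
\textsl{Step 1: A finite stock of vertices.} Put $\delta_{-1}=1$. For $j=0,\dots,k$ we construct a finite set $S_j\subset B$ and a number $0<\delta_j\leq\delta_{j-1}$. Let $\mathfrak S_{j-1}$ denote the finite family of convex hulls of sets that contain at most one point from each of $S_0,\dots,S_{j-1}$ and no other points. It includes the empty set. We require:
\begin{enumerate}
\item[$(*)_j$] For every $(\zeta_i)\in\prod_i\cF_i$ there is a point $z\in S_j$ such that, for all $i\in\cI$ and all $\Sigma\in\mathfrak S_{j-1}$,
$$
\Phi_i(\zeta_i,\Sigma)\geq\delta_{j-1}/2\quad\Longrightarrow\quad\Phi_i(\zeta_i,\conv(\Sigma\cup\{z\}))\geq\delta_j.
$$
\end{enumerate}

Suppose that $S_0,\dots,S_{j-1}$ are given, and fix $(\zeta_i)$. Consider a pair $(i,\Sigma)$ with $\Sigma\cap Z_{\zeta_i}=\emptyset$. If $\Sigma$ is nonempty and $\conv(\Sigma\cup\{z\})$ meets $Z_{\zeta_i}$, then
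$$
z=\frac{y'-(1-s)y}{s}\qquad\text{for some }y'\in Z_{\zeta_i},\quad y\in\Sigma,\quad0<s\leq1.
$$
Such points $z$ form a semialgebraic set of dimension at most $(N-\kappa_U)+(j-1)+1<N$. If $\Sigma$ is empty, the corresponding set is $Z_{\zeta_i}$. Choose $z\in B$ outside these finitely many sets.

Then $\Phi_i(\zeta_i,\conv(\Sigma\cup\{z\}))>0$ for every pair with $\Phi_i(\zeta_i,\Sigma)>0$. By continuity, the same $z$ satisfies the implication in $(*)_j$, with some positive constant, on a neighborhood of $(\zeta_i)$. Since $\prod_i\cF_i$ is compact, finitely many points $z$ and one constant $\delta_j$ suffice.
\medskip

\textsl{Step 2: The choice of the vertices.} Put $\delta=\delta_k/2$. Choose $\eta$ so that moving $\zeta$ by at most $\eta$ changes $\Phi_i(\zeta,z)$ by at most $\delta_k/4$, for all $i$ and all $z\in B$. Let $O$ be a member of color $j$ that meets some $A_i$. Pick $\zeta_i^O\in\zeta_i(A_i\cap O)$ when this set is nonempty, and pick $\zeta_i^O$ arbitrarily otherwise. Let $z_O\in S_j$ be the point given by $(*)_j$ for the tuple $(\zeta_i^O)$.

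Let $\omega\in A_i$, and let $O_1,\dots,O_a$ be the members containing $\omega$, with colors $j_1<\dots<j_a$. Put $\Sigma_0=\emptyset$ and $\Sigma_b=\conv\{z_{O_1},\dots,z_{O_b}\}$. We claim that
$$
\Phi_i(\zeta_i(\omega),\Sigma_b)\geq\tfrac34\delta_{j_b}\qquad(1\leq b\leq a).
$$
For $b\geq2$, induction and \eqref{E:mesh} give
$$
\Phi_i(\zeta_i^{O_b},\Sigma_{b-1})\geq\tfrac12\delta_{j_{b-1}}\geq\tfrac12\delta_{j_b-1}.
$$
For $b=1$ the left-hand side is infinite. So $(*)_{j_b}$ gives $\Phi_i(\zeta_i^{O_b},\Sigma_b)\geq\delta_{j_b}$, and the claim follows from \eqref{E:mesh}. Since $z(\omega)\in\Sigma_a$, the proof is complete.
\end{proof}

\section{Approximation on a Parameter Space}\label{S:approx}

Let $U$ be as in Section \ref{SS:unstable}. Give it the right-invariant Riemannian metric $\rho$ defined by the norm on $\fu$, and write $D_t(u)=g_tug_{-t}$. Let $\lambda$ and $\sigma$ now be the largest eigenvalue and the trace of $\mathrm{ad}\,Y$ on $\fu$. For $t\geq0$, the map $D_t$ multiplies distances by a factor between $e^t$ and $e^{\lambda t}$, and it multiplies Haar measure by $e^{\sigma t}$. We write $|u|=\rho(e,u)$, so that $|uu'|\leq|u|+|u'|$ and $|\exp z|\leq\|z\|$.

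\begin{theorem}\label{T:approx}
Let $\Omega$ be a compact metric space with $k:=\dim\Omega<\kappa_U$, and let $x:\Omega\to X$ be continuous. Let $\Omega_0\subseteq\Omega$ be closed with $F^+x(\Omega_0)$ bounded, and let $\epsilon>0$. Then there is a continuous map $h:\Omega\to U$ with $|h|\leq\epsilon$ and $h|_{\Omega_0}=e$ such that $\bigcup_\omega F^+h(\omega)x(\omega)$ is bounded.
\end{theorem}

\subsection{Choice of parameters}\label{SS:parameters}
Let $\delta,\eta$ be given by Proposition \ref{P:general}. Choose $\theta\in(0,1)$ so that every $w\in U$ with $|w|\leq2\theta$ moves the points of each $\cF_i$ by at most $\eta$ and satisfies
\begin{equation}\label{E:theta}
\|wv\|\leq2\|v\|,\qquad\|(w-1)\exp(z)v\|\leq\tfrac\delta2\|v\|\qquad(v\in V_i,\ z\in B).
\end{equation}
Let $\tau$ be any number with $2\sum_{l\geq1}e^{-l\tau}\leq\theta$. Let $T\geq0$ satisfy $3e^{-T}\leq\epsilon$. Choose $R>1$ so that
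\begin{equation}\label{E:R}
\|g_\tau av\|\geq\frac2{\delta R}\|v\|\qquad(v\in V_i,\ a\in U,\ |a|\leq2).
\end{equation}
Finally, let $c_i$ be given by Proposition \ref{P:cusp}(ii) for the constant $2R$. We take them so small that
\begin{equation}\label{E:start}
\mu_i>Rc_i\qquad\text{on }g_Tx(\Omega)\text{ and on }F^+x(\Omega_0).
\end{equation}

\subsection{The construction}\label{SS:construction}
Let $u_0,u_1,\dots$ be elements of $U$ with $|u_q|\leq\theta$. For Theorem \ref{T:approx} we take $u_q=e$; other choices are used in Section \ref{SS:random}. We define continuous maps $x_q:\Omega\to X$ and $z_q:\Omega\to B$ by
$$
x_0=g_Tx,\qquad x_{q+1}=g_\tau a_qx_q,\qquad a_q=u_q\exp(z_q),
$$
and we maintain the inequalities
\begin{equation}\label{E:invariant}
\mu_i(x_q(\omega))\geq c_i\qquad\text{for all }i\in\cI,\ \omega\in\Omega.
\end{equation}

Suppose that \eqref{E:invariant} holds for $q$. Put
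$$
A_{i,q}=\{\omega\in\Omega:\mu_i(x_q(\omega))\leq Rc_i\}.
$$
For $\omega$ in this closed set, the vectors of norm at most $2Rc_i$ in $\Delta_i(x_q(\omega))$ span one line $\zeta_{i,q}(\omega)\in\cF_i$. This line depends continuously on $\omega$, because $\Delta_i$ is discrete. By (D1) there is a $k$-colored cover satisfying \eqref{E:mesh}. Let $z_q$ be the map given by Proposition \ref{P:general} for such a cover.

For $q<q'$ we have
\begin{equation}\label{E:tail}
x_{q'}=g_{(q'-q)\tau}\,w_{q,q'}\exp(z_q)\,x_q,\qquad w_{q,q'}=D_{-(q'-1-q)\tau}(a_{q'-1})\cdots D_{-\tau}(a_{q+1})\,u_q.
\end{equation}
Since $|a_l|\leq2$, the choice of $\tau$ gives $|w_{q,q'}|\leq2\theta$.

\begin{lemma}\label{L:induction}
If $z_0,\dots,z_{q'-1}$ have been constructed, then \eqref{E:invariant} holds for $q'$.
\end{lemma}
\begin{proof}
Fix $\omega$ and $v_{q'}\in\Delta_i(x_{q'}(\omega))$. Define $v_q\in\Delta_i(x_q(\omega))$ for $q<q'$ by $v_{q+1}=g_\tau a_q(\omega)v_q$. We may assume that $\|v_{q'}\|\leq Rc_i$. Let $q$ be the least index with $\|v_q\|\leq Rc_i$. By \eqref{E:start} we have $q\geq1$, and then \eqref{E:R} gives $\|v_q\|\geq2c_i/\delta$. This settles the case $q=q'$.

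If $q<q'$, then $\omega\in A_{i,q}$ and $v_q$ spans $\zeta_{i,q}(\omega)$. By \eqref{E:tail}, \eqref{E:protect}, \eqref{E:theta} and the choice of $z_q$,
$$
\|v_{q'}\|\geq\|\pi_i(w_{q,q'}\exp(z_q)v_q)\|\geq\left(\delta-\tfrac\delta2\right)\|v_q\|\geq c_i.\qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{T:approx}}\label{SS:limit}
As $q'\to\infty$, the maps $w_{q,q'}\exp(z_q)$ converge uniformly to a continuous map $b_q:\Omega\to U$. It satisfies $|b_q|\leq3$ and $b_q=D_{-\tau}(b_{q+1})a_q$. Put $h=D_{-T}(b_0)$. Then $|h|\leq\epsilon$ and
$$
g_{T+q\tau}\,h(\omega)x(\omega)=b_q(\omega)x_q(\omega)\qquad(q\geq0).
$$
By \eqref{E:invariant} and Proposition \ref{P:cusp}(i), these points lie in a fixed compact set. So $\bigcup_\omega F^+h(\omega)x(\omega)$ is bounded.

It remains to arrange that $h=e$ on $\Omega_0$. Recall that $u_q=e$. Suppose that $z_0,\dots,z_{q-1}$ vanish on $\Omega_0$. Then $x_q=g_{T+q\tau}x$ on $\Omega_0$, and by \eqref{E:start} this set is disjoint from every $A_{i,q}$. We take the cover at step $q$ so fine that no member meets both $\Omega_0$ and $\bigcup_iA_{i,q}$. Then $z_q$ also vanishes on $\Omega_0$. This completes the proof.\qed

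\medskip
For $x\in X$ write $E_{U,x}=\{u\in U:F^+ux\text{ is bounded}\}$. The next corollary removes the uniformity assumption on $\Omega_0$.

\begin{corollary}\label{C:relative}
Let $\Omega$ be a compact metric space with $\dim\Omega<\kappa_U$, and let $\Omega_0$ be a nonempty closed subset. Every continuous map $\Omega_0\to E_{U,x}$ extends to a continuous map $\Omega\to E_{U,x}$.
\end{corollary}
\begin{proof}
By Tietze's theorem the map extends to $f_0:\Omega\to U$. Put $C_0=\emptyset$, and for $l\geq1$ let $C_l$ be the set of points at distance at least $1/l$ from $\Omega_0$. Suppose that $f_{l-1}$ is given and $F^+f_{l-1}(C_{l-1})x$ is bounded. Apply Theorem \ref{T:approx} to the map $f_{l-1}x$ and the closed set $C_{l-1}$, to obtain $h$ with $\|\log h\|\leq2^{-l}$. Let $\psi:\Omega\to[0,1]$ be continuous, equal to $0$ on $\Omega_0$ and to $1$ on $C_l$. Put $f_l=\exp(\psi\log h)f_{l-1}$. Then $f_l=f_{l-1}$ on $\Omega_0\cup C_{l-1}$, and $F^+f_l(C_l)x$ is bounded. The maps $f_l$ converge uniformly to the required extension.
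\end{proof}

\subsection{The randomized construction}\label{SS:random}

\begin{proposition}\label{P:dimension}
Let $\cK\subseteq U$ be compact and nonempty with $k:=N-\dim\cK<\kappa_U$. Then for every $x\in X$ the set $\cK\cap E_{U,x}$ is nonempty and has Hausdorff dimension at least $\sigma/\lambda-k$.
\end{proposition}

\begin{proof}
By Lemma \ref{L:Alex} there are a $k$-dimensional polyhedron $\Omega$, a map $f:\Omega\to U$ and $\epsilon>0$ such that every continuous map within distance $\epsilon$ of $f$ meets $\cK$. We may assume that $\Omega$ is as in Lemma \ref{L:cubes} and that $f$ is Lipschitz.

Run the construction for the map $\omega\mapsto f(\omega)x$ with $\Omega_0=\emptyset$. For every sequence $(u_q)$, the resulting map $\tilde f=hf$ takes values in $E_{U,x}$ and meets $\cK$. So $\cK\cap E_{U,x}\neq\emptyset$. Now fix $0<s<\sigma/\lambda-k$. Below, the constants $C_1,C_2$ do not depend on $\tau$.
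\medskip

\textsl{Step 1: Lipschitz bounds.} Put $y_0=D_T(f)$ and $y_{q+1}=D_\tau(a_qy_q)$. Then
$$
x_q=y_q\,g_{T+q\tau}x,\qquad D_{T+q\tau}(\tilde f)=b_qy_q.
$$
Suppose that $y_q$ is $L_q$-Lipschitz with $L_q\geq1$. At step $q$ we use the cover from Lemma \ref{L:cubes} with $\ell=\theta/L_q$. Let us check \eqref{E:mesh}. If $\omega,\omega'\in A_{i,q}$ lie in one member, then $x_q(\omega')=wx_q(\omega)$ with $|w|\leq\theta$. By \eqref{E:theta}, $w$ takes a shortest vector of $\Delta_i(x_q(\omega))$ to a vector of norm at most $2Rc_i$. So $\zeta_{i,q}(\omega')=w\zeta_{i,q}(\omega)$, and \eqref{E:mesh} holds.

The map $z_q$ is then $O(L_q)$-Lipschitz. Left multiplication by the elements $a$ with $|a|\leq2$ is uniformly Lipschitz on $U$. So we may take
$$
L_q=L_0(C_1e^{\lambda\tau})^q,
$$
independently of $(u_q)$. Fix a set $\Omega^{(q)}\subseteq\Omega$ with $O(L_q^k)$ points that is $L_q^{-1}$-dense.
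\medskip

\textsl{Step 2: The random elements.} Let $\cN$ be a maximal subset of $\{u:|u|\leq\theta\}$ such that $D_\tau(\cN)$ is $1$-separated. Comparing volumes gives $|\cN|\gg e^{\sigma\tau}$. Let the $u_q$ be independent and uniformly distributed in $\cN$. We let $z_q$ depend only on $u_0,\dots,u_{q-1}$.

Fix $\omega\in\Omega$ and $y\in U$, and condition on $u_0,\dots,u_{q-1}$. Then $y_{q+1}(\omega)=D_\tau(u_q)y'$ for a fixed $y'\in U$. Since $\rho$ is right-invariant, a ball of radius $5$ contains a bounded number of points of a $1$-separated set. Hence
\begin{equation}\label{E:onestep}
\mathbf P\bigl(\rho(y_{q+1}(\omega),y)\leq5\bigm|u_0,\dots,u_{q-1}\bigr)\leq C_2e^{-\sigma\tau}.
\end{equation}

\textsl{Step 3: Hitting probabilities.} Put $\epsilon_q=e^{-\lambda(T+q\tau)}$. Suppose that $\tilde f(\Omega)$ meets the closed ball of radius $\epsilon_q$ about $y$, and write $y^{(j)}=D_{T+j\tau}(y)$. Since $|b_q|\leq3$, some $\omega\in\Omega^{(q)}$ satisfies $\rho(y_q(\omega),y^{(q)})\leq5$. Also
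$$
\rho(y_j(\omega),y^{(j)})\leq2+e^{-\tau}\rho(y_{j+1}(\omega),y^{(j+1)})\qquad\text{and}\qquad e^{-\tau}\leq\tfrac12.
$$
So $\rho(y_j(\omega),y^{(j)})\leq5$ for all $j\leq q$. By \eqref{E:onestep}, the probability that such an $\omega\in\Omega^{(q)}$ exists is
$$
\ll L_q^k(C_2e^{-\sigma\tau})^q\ll\bigl(C_1^kC_2e^{(k\lambda-\sigma)\tau}\bigr)^q\ll\epsilon_q^s,
$$
provided that $\tau$ was chosen large enough. The implied constants do not depend on $q$ or $y$.

Cover $\cK\cap E_{U,x}$ by countably many balls of radii $t_l\leq\epsilon_0$. For every outcome $(u_q)$, the set $\tilde f(\Omega)$ meets one of these balls. Hence $1\ll\sum_lt_l^s$, and so $\dim_H(\cK\cap E_{U,x})\geq s$.
\end{proof}

\section{Proofs of Main Theorems}\label{S:proofs}

\subsection{Proofs of the results on bounded orbits and matrices}

\begin{proof}[Proof of Theorem \ref{T:main}]
The first assertion is Theorem \ref{T:approx} with $U=H$, since $\kappa_H=\kappa$. Suppose that $\kappa<\infty$, and fix $x_*\in X$. By Lemma \ref{L:kappaH} there is a vector $v\in\Delta_i(x_*)$ with $\codim Z_{[v]}=\kappa$. Let $\Omega\subset\Lie(H)$ be the disk given by Lemma \ref{L:link}, and put $x(\omega)=\exp(\omega)x_*$. If $h$ is continuous and close enough to $e$, then $\log(h(\omega)\exp\omega)\in Z_{[v]}$ for some $\omega$. The trajectory of $h(\omega)x(\omega)$ then diverges.
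\end{proof}

\begin{proof}[Proof of Corollary \ref{C:X}]
By (D2) we may assume that $\cK$ lies in a chart. Lemma \ref{L:Alex} gives a map $\Omega\to X$ with $\dim\Omega<\kappa$, all of whose small perturbations meet $\cK$. By Theorem \ref{T:main}, one of these perturbations has uniformly bounded $F^+$-orbits. For the second assertion, perturb once more, using Theorem \ref{T:main} for $F^-$. The second perturbation lies in the subgroup contracted by $F^+$, so the $F^+$-orbits remain bounded.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:H} and \ref{T:matrix}]
Let $(U,x)$ be a sharp pair, and put $E=E_{U,x}$. Proposition \ref{P:dimension} gives the positive part of (i). Corollary \ref{C:relative}, applied to disks of dimension at most $\kappa_U-1$ and their boundaries, shows that $E$ is $(\kappa_U-2)$-connected.

By sharpness, $E$ misses $\exp(Z)$ for a real algebraic set $Z\subset\fu$ of codimension $\kappa_U$. This gives the negative part of (i). By Lemma \ref{L:link} there is a $(\kappa_U-1)$-sphere that is not null-homotopic in $U\setminus\exp(Z)$. By Theorem \ref{T:approx}, a small perturbation of this sphere lies in $E$. It is not null-homotopic in $E$.

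Theorem \ref{T:H} now follows from Lemma \ref{L:kappaH}, and Theorem \ref{T:matrix} follows from Lemma \ref{L:kappaU} and its proof. In the latter case the exponents on $\fu$ are proportional to the numbers $r_i+s_j$, whose sum is $m+n$.
\end{proof}

\subsection{Proof of Theorem \ref{T:geo} on bounded geodesics}
Let $p=Kg_*\Gamma$, and identify $S_pM$ with the unit sphere of $\fp$. Let $\fa\subseteq\fp$ be a maximal abelian subspace, and let $\cS$ be the set of unit vectors in a closed Weyl chamber of $\fa$. The sphere is the disjoint union of the orbits $O_Y=\Ad(K)Y$ with $Y\in\cS$, and the projection $S_pM\to\cS$ is continuous. We have
\begin{equation}\label{E:fibre}
\dim O_Y\leq\dim S_pM-\dim\cS,
\end{equation}
with equality for regular $Y$.

The ray in the direction $\Ad(k^{-1})Y$ is $K\exp(tY)kg_*\Gamma$. Let $H_Y$ and $P_Y^-$ be the groups $H$ and $P^-$ of the flow $\exp(tY)$. The map $\Ad(k^{-1})Y\mapsto P_Y^-k$ identifies $O_Y$ with $P_Y^-\backslash G$. This manifold is covered by the charts $H_Y\ni h\mapsto P_Y^-hk$, $k\in K$. In such a chart, the bounded rays correspond to the set $E_{H_Y,kg_*\Gamma}$.

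Let $\cK\subseteq S_pM$ be compact of codimension less than $\kappa(M)$. By (D3) and \eqref{E:fibre}, some nonempty fibre $\cK\cap O_Y$ has codimension less than $\kappa(M)\leq\kappa(Y)$ in $O_Y$. By (D2), so does a compact piece of it inside one chart. By Proposition \ref{P:dimension}, this piece contains a bounded direction.

For the second assertion, note that a vector contracted by $\exp(tY)$ is also contracted by $\exp(tY')$ for all $Y'\in\cS$ close to $Y$. So $\kappa(M)$ is attained at a regular $Y$. It is finite, since $M$ is not compact. By Lemma \ref{L:kappaH} there are a vector $v\in\Delta_i(g_*\Gamma)$ and a submanifold $Z\subset H_Y$ of codimension $\kappa(M)$ such that $\exp(tY)hv\to0$ for all $h\in Z$. The same holds for all $Y'$ in a neighborhood $\cS'$ of $Y$. Near a regular direction, the pairs $(Y',h)$ are smooth coordinates on $S_pM$. So $\cS'\times Z$ is the required submanifold.\qed

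\subsection{Proof of Theorem \ref{T:several} on several weights}
For each pair $(i,j)$ choose a weight $(\br,\bs)$, close to the equal weight, with the following two properties.
\begin{enumerate}
\item[(a)] The entry $r_i$ is larger than all other entries of $\br$, and $s_j$ is larger than all other entries of $\bs$.
\item[(b)] One has $r(I)\neq s(J)$ whenever $0<|I|+|J|<d$.
\end{enumerate}
Let $X_c$ be the compact set of unimodular lattices in $\RR^d$ with no nonzero vector of norm less than $c$. Let $E_c$ be the closed set of matrices $A$ such that $F^+u_A\ZZ^d\subseteq X_c$ for all $mn$ flows \eqref{E:Dani}. The intersection in the theorem is $\bigcup_lE_{1/l}$. By (D2) and (D4), it suffices to show that each $E_c$ has dimension at most zero.

Fix $(i,j)$, and let $g_t$ be the corresponding flow. Let $e_{ij}$ be the elementary $m\times n$ matrix, and write $u(a)=u_{ae_{ij}}$.
\medskip

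\textsl{Step 1: No lattice $\Lambda$ satisfies $g_tu(a)\Lambda\in X_c$ for all $t,a\in\RR$.} Suppose that the set $\cY$ of such lattices is nonempty. It is compact and $F$-invariant. For $\Lambda\in\cY$ let $W(\Lambda)$ be the smallest $\Lambda$-rational subspace that contains $e_i$. By Kronecker's theorem, $(\Lambda\cap W(\Lambda))+\RR e_i$ is dense in $W(\Lambda)$.

Suppose that $W(\Lambda)=\RR^d$. Then there is a vector $v\in\Lambda$ with $v_{m+j}\neq0$ whose coordinates other than $v_i$ are all smaller than $c/d$. For $a=-v_i/v_{m+j}$ we get $0<\|u(a)v\|<c$, which is impossible. So $W(\Lambda)$ is a proper subspace.

The covolume of $\Lambda\cap W(\Lambda)$ is a finite Borel function on $\cY$, and $W(g_t\Lambda)=g_tW(\Lambda)$. By (b), the flow has no zero weight on $\bigwedge^l\RR^d$ for $0<l<d$. So along every orbit in $\cY$ this function tends to infinity as $t\to+\infty$ or as $t\to-\infty$. This contradicts Poincar\'e recurrence for an $F$-invariant probability measure on $\cY$.
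\medskip

\textsl{Step 2: Escape on both sides.} Let $\cY_c$ be the compact set of lattices $\Lambda$ with $F\Lambda\subseteq X_c$. For each $\Lambda\in\cY_c$ and each sign, there is a number $a\in\pm[1,\infty)$ with $F^+u(a)\Lambda\not\subseteq X_c$. Indeed, otherwise any limit point of $g_tu(\pm2)\Lambda$ as $t\to+\infty$ would contradict Step 1.

By compactness there are an open set $\cO\supseteq\cY_c$ and constants $C,\epsilon>0$ with the following property. For each $\Lambda\in\cO$ and each sign, there is a number $a\in\pm[1,C]$ such that
$$
F^+u_{ae_{ij}+A'}\Lambda\not\subseteq X_c\qquad\text{whenever }\|A'\|\leq\epsilon.
$$
We take the same $C$ for all pairs $(i,j)$.
\medskip

\textsl{Step 3: Enclosing a point in a box.} Let $A\in E_c$, and let $\ell>0$ be small. Define $t$ by $\ell=e^{-(r_i+s_j)t}$. All limit points of the trajectory of $u_A\ZZ^d$ lie in $\cY_c$, so $g_tu_A\ZZ^d\in\cO$. Let $a_{ij}^{\pm}$ be the two numbers given by Step 2 for this lattice.

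Consider a matrix $A''$ whose $(i,j)$ entry is $a_{ij}^{\pm}\ell$ and whose other entries are at most $C\ell$ in absolute value. By (a), if $\ell$ is small enough, then
$$
g_tu_{A''}g_{-t}=u_{a_{ij}^{\pm}e_{ij}+A'}\qquad\text{with }\|A'\|\leq\epsilon.
$$
Hence $A+A''\notin E_c$. Doing this for all $(i,j)$, we see that the boundary of the box
$$
A+\prod_{i,j}\,[a_{ij}^-\ell,\ a_{ij}^+\ell]
$$
is disjoint from $E_c$. These boxes are arbitrarily small neighborhoods of $A$. So $\dim E_c\leq0$. The intersection is nonempty by \cite{Wu26a}, and the proof is complete.\qed

\end{document}
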